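\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\oc}{\hat{\mathbb C}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bowen parameter and wandering domains]
{Bowen Parameter and the Abundance of Wandering Domains for Rational Semigroups}
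\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the size of the set of finitely generated rational semigroups with wandering domains. Fix any number $s\ge2$ of generators and any degrees at least two. We show that the semigroups whose Fatou set is non-empty and has only wandering components form a set of full Hausdorff dimension in the parameter space. Among polynomial semigroups, those with a wandering domain also have full dimension. In both cases full dimension is attained on the boundary of the set of expanding semigroups. The main step shows that adding generators to a suitable expanding semigroup with Bowen parameter $\delta$ creates wandering domains on a set of codimension at most $2-\delta$. Consequently, the no wandering domains conjecture of Hinkkanen and Martin cannot be saved by excluding countably many real-analytic relations among the generators.
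\end{abstract}
\maketitle

\section{Introduction}

A \textbf{rational semigroup} is a family $G$ of non-constant rational maps of the Riemann sphere $\oc$ which is closed under composition. Its Fatou set $F(G)$ is the largest open set on which $G$ is normal, and its Julia set $J(G)$ is the complement of $F(G)$. The dynamical study of these semigroups goes back to Hinkkanen and Martin (\cite{HM}) and to Zhou and Ren (\cite{ZR}).

The best understood semigroups $\langle f_1,\ldots,f_s\rangle$ are the expanding ones. They form an open set $\Exp(s)$ of multi-maps $f=(f_1,\ldots,f_s)$, and their basic invariant is the \textbf{Bowen parameter} $\delta(f)$, the zero of the pressure function. Under the open set condition it is the Hausdorff dimension of $J(G)$ (\cite{S5}). Sumi and Urba\'nski proved that it is real-analytic (\cite{SU1}), bounded it from below by the ratio of entropy and Lyapunov exponent (\cite{SU2}), and studied Julia sets with overlaps in transversal families (\cite{SU3}). In this paper we show that the Bowen parameter also gives a lower bound for the size of a phenomenon which occurs where expansion breaks down.

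A component of $F(G)$ is a \textbf{wandering domain} if its images under the elements of $G$ lie in infinitely many different components. By Sullivan's theorem a single rational map has none (\cite{Sul}; see \cite{Ye} for a recent elementary proof). Hinkkanen and Martin extended this to nearly abelian semigroups, gave an infinitely generated semigroup with a wandering domain, and conjectured that finitely generated semigroups have none (\cite[Section 5]{HM}). Sumi proved the conjecture for hyperbolic semigroups and for classes of sub-hyperbolic and semi-hyperbolic semigroups (\cite{S1,S4}).

Wandering domains can be produced by an exact orbit relation together with a resonance between two multipliers (Example~\ref{ex:quad}). One might hope that such coincidences are their only source, so that Sullivan's theorem would survive outside a countable union of subvarieties. Our main result shows that this is far from true. Let $\Rat_d$ and $\cP_d$ denote the spaces of rational maps and of polynomials of degree $d$. Their real dimensions are $4d+2$ and $2d+2$.

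\begin{thm}[Theorem~\ref{t:full}]\label{t:fullint}
Let $s\ge2$ and $d_1,\ldots,d_s\ge2$, and write $G=\langle f_1,\ldots,f_s\rangle$.
\begin{itemize}
\item[(1)] The set of $f\in\Rat_{d_1}\times\cdots\times\Rat_{d_s}$ for which $F(G)\ne\emptyset$ and every component of $F(G)$ is wandering has full Hausdorff dimension $\sum_j(4d_j+2)$.
\item[(2)] The set of $f\in\cP_{d_1}\times\cdots\times\cP_{d_s}$ for which $G$ has a wandering domain has full Hausdorff dimension $\sum_j(2d_j+2)$.
\end{itemize}
Both statements remain true if we require in addition that $f\in\partial\Exp(s)$ and that all critical values of the generators lie in $F(G)$.
\end{thm}

Thus the conjecture fails for every choice of $s\ge2$ and of degrees at least two, and no countable union of real hypersurfaces contains all the exceptions. The semigroups in (1) have no Fatou component with a finite orbit, although they are limits of expanding semigroups, for which every component has a finite orbit. For polynomials the component containing $\infty$ is invariant, so (2) cannot be stated in the form (1).

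Theorem~\ref{t:fullint} is deduced from the following estimate and from Shishikura's theorem on Julia sets of dimension close to two (\cite{Sh}).

\begin{thm}[Theorem~\ref{t:bowen}]\label{t:bowenint}
Let $1\le k<s$, and let $g=(g_1,\ldots,g_k)$ be an expanding multi-map with all degrees at least two. Put $H=\langle g_1,\ldots,g_k\rangle$. Suppose that the sets $g_i^{-1}(J(H))$ are pairwise disjoint and that $F(H)$ has components of arbitrarily small diameter. Fix $d_{k+1},\ldots,d_s\ge2$. Then the set of $(f_{k+1},\ldots,f_s)$ of these degrees for which $(g_1,\ldots,g_k,f_{k+1},\ldots,f_s)$ has the properties in Theorem~\ref{t:fullint} has Hausdorff codimension at most $2-\delta(g)$. This holds for rational maps, and for polynomials if the $g_i$ are polynomials.
\end{thm}

The new generator $f_{k+1}$ has an attracting fixed point $a\in J(H)$, and it moves a disc towards $a$ through positions close to $a+v\mu^n$. We need all these discs to fall into small components of $F(H)$. This is one condition on $a$ for each $n$. A geometric lemma shows that each condition can be met, whatever the direction of $v\mu^n$, by prescribing a bounded number of symbols in the itinerary of $a$. When $\mu$ is small the prescribed symbols are sparse, so the admissible points $a$ have dimension close to $\delta(g)$.

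The idea of playing an attracting multiplier against expansion on a Julia set is close to the work of Peters and Vivas on wandering Fatou disks for resonant skew products (\cite{PV}). Our examples in Section~\ref{s:ex} use their resonance, while Theorem~\ref{t:bowenint} needs none. Wandering domains are also known for non-autonomous iteration (\cite{Co}) and for polynomial maps of $\C^2$ (\cite{ABDPR}). These concern different Fatou sets, since for a semigroup all compositions must be controlled at once. Our geometric lemma is in the spirit of Ekeland's principle (\cite{Ek}), and our Cantor set resembles those used for non-dense orbits (\cite{U}).

\section{Preliminaries}

We collect here the definitions and the known results which we use. We write $D(z,r)$ for the open Euclidean disc, $\CV(h)$ for the set of critical values of $h$, $\HD$ for Hausdorff dimension, and $\cH^t$ for Hausdorff outer measure. From now on all generators have degree at least two.

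\begin{dfn}
Let $G=\langle f_1,\ldots,f_s\rangle$ and $G^*=G\cup\{\mathrm{id}\}$. For a word $\om=(\om_1,\ldots,\om_n)$ in $\{1,\ldots,s\}$ we put $f_\om=f_{\om_n}\circ\cdots\circ f_{\om_1}$. The \textbf{postcritical set} $P(G)$ is the closure of $G^*(\bigcup_j\CV(f_j))$. We call $G$ \textbf{hyperbolic} if $P(G)\subset F(G)$. A polynomial semigroup is \textbf{postcritically bounded} if $P(G)\setminus\{\infty\}$ is bounded in $\C$.
\end{dfn}

The set $F(G)$ is forward invariant, and $J(G)=\bigcup_jf_j^{-1}(J(G))$. If $H\subset G$ is a subsemigroup, then $F(G)\subset F(H)$. By Montel's theorem, an open set which omits three points and is mapped into itself by every generator is contained in $F(G)$.

\begin{dfn}[\cite{HM}]
For a component $U$ of $F(G)$ and $h\in G$, let $U_h$ be the component containing $h(U)$. We call $U$ \textbf{wandering} if $\{U_h:h\in G\}$ is infinite.
\end{dfn}

\begin{dfn}[\cite{S3,S5}]
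The \textbf{skew product} of $f=(f_1,\ldots,f_s)$ is the map $\tilde f(\om,z)=((\om_2,\om_3,\ldots),f_{\om_1}(z))$ of $\{1,\ldots,s\}^{\mathbb N}\times\oc$. Its Julia set $J(\tilde f)$ is the closure of the set of $(\om,z)$ such that the maps $f_{\om_n}\circ\cdots\circ f_{\om_1}$ are not normal near $z$. We call $f$ \textbf{expanding}, and write $f\in\Exp(s)$, if the spherical derivatives of these maps at $z$ grow exponentially in $n$, uniformly for $(\om,z)\in J(\tilde f)$. In this case $P(t,f)$ denotes the pressure of the potential $-t\log\|f_{\om_1}'(z)\|$ on $J(\tilde f)$, and the \textbf{Bowen parameter} $\delta(f)$ is its unique zero.
\end{dfn}

\begin{rem}\label{r:known}
The following facts are standard (see \cite{S2,S3,S5,PU} and the summary in \cite[Section 2]{SU2}).
\begin{itemize}
\item[(1)] $f$ is expanding if and only if $G$ is hyperbolic, and $\Exp(s)$ is open.
\item[(2)] $J(\tilde f)$ is completely invariant and projects onto $J(G)$. If $f$ is expanding, then $\tilde f$ is topologically exact on $J(\tilde f)$.
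\item[(3)] If $f$ is expanding and $x\in J(G)$, then
$$
P(t,f)=\lim_{n\to\infty}\frac1n\log\sum_{|\om|=n}\ \sum_{f_\om(y)=x}\|f_\om'(y)\|^{-t},
$$
and this is positive for $t<\delta(f)$. If $s=1$, then $\delta(f)=\HD(J(G))$.
\end{itemize}
\end{rem}

\begin{dfn}
We say that $f$ is \textbf{separated} if the sets $f_j^{-1}(J(G))$ are pairwise disjoint. This is automatic for $s=1$, and it follows from the separating open set condition of \cite{SU2}. We say that $f$ has \textbf{small components} if $F(G)$ has components of arbitrarily small spherical diameter.
\end{dfn}

We treat two cases together. In the \textbf{rational case} $\cM_d$ stands for $\Rat_d$, and in the \textbf{polynomial case} it stands for $\cP_d$. Dimensions in these manifolds refer to any Riemannian metric.

\begin{dfn}
Let $\cW=\cW(d_1,\ldots,d_s)$ be the set of $f\in\cM_{d_1}\times\cdots\times\cM_{d_s}$ with the following properties.
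\begin{itemize}
\item[(W1)] $G$ has a wandering domain. In the rational case, every component of $F(G)$ is wandering.
\item[(W2)] $\CV(f_j)\subset F(G)$ for each $j$.
\item[(W3)] $f$ is not expanding, but it is a limit of expanding elements of $\cM_{d_1}\times\cdots\times\cM_{d_s}$.
\end{itemize}
\end{dfn}

The \textbf{hyperbolic dimension} of a rational map is the supremum of the dimensions of the compact forward invariant sets on which it is expanding. It is at most the dimension of the Julia set.

\begin{thm}[{\cite[Property (1.3) and Corollary 3]{Sh}}]\label{t:sh}
The hyperbolic dimension is lower semicontinuous on $\Rat_d$. For each $t<2$ there is a parameter $c$ on the boundary of the Mandelbrot set such that $z^2+c$ has hyperbolic dimension larger than $t$.
\end{thm}

The next lemma is a consequence of Eilenberg's inequality, which requires no measurability.

\begin{lem}[{\cite[2.10.25]{Fe}}]\label{l:eil}
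Let $M_1,M_2$ be Riemannian manifolds, $m=\dim_\R M_2$, and $E\subset M_1\times M_2$. If $\cH^t(\{z:(z,w)\in E\})>0$ for all $w$ in a non-empty open subset of $M_2$, then $\cH^{t+m}(E)>0$.
\end{lem}

\section{Results}

We begin with the estimate in terms of the Bowen parameter.

\begin{thm}\label{t:bowen}
Let $1\le k<s$ and $d_1,\ldots,d_s\ge2$. Let $g\in\cM_{d_1}\times\cdots\times\cM_{d_k}$ be expanding and separated, with small components. Put $N=\sum_{j>k}\dim_\R\cM_{d_j}$ and
$$
\cW_g=\{(f_{k+1},\ldots,f_s):(g_1,\ldots,g_k,f_{k+1},\ldots,f_s)\in\cW\}.
$$
Then $\cH^{N-2+t}(\cW_g)>0$ for every $0<t<\delta(g)$.
\end{thm}

The proof needs several lemmas, throughout which $g$ and $t$ are fixed. Put $H=\langle g_1,\ldots,g_k\rangle$, $J=J(H)$ and $J_i=g_i^{-1}(J)$. We may assume that $\infty\in P(H)$. This is automatic in the polynomial case, and in the rational case we conjugate by a M\"obius map, which preserves $\cW$. Then $J\subset\C$.

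Since $g$ is separated, the sets $J_i$ have pairwise disjoint compact neighborhoods $X_i\subset\C$ such that $g_j(X_i)\subset F(H)$ for $j\ne i$. Define $T$ on $\bigcup_iX_i$ by $T=g_i$ on $X_i$. A point $z$ of this union is in $J$ if and only if $T(z)\in J$. The projection of $J(\tilde g)$ onto $J$ is injective and conjugates $\tilde g$ to $T$. Hence $T$ is topologically exact on $J$.

Let $r>0$ be so small that $D(x,2r)\cap P(H)=\emptyset$ for all $x\in J$. A \textbf{branch} at $x\in J$ of order $n=n(\psi)\ge0$ is a holomorphic map $\psi:D(x,2r)\to\C$ such that $g_\om\circ\psi=\mathrm{id}$ for a word $\om$ of length $n$. Every local inverse of $g_\om$ at a point of $D(x,2r)$ extends to a branch. Put $\|\psi\|=|\psi'(x)|$. By Koebe's distortion theorem there is an absolute constant $K\ge2$ such that
\begin{equation}\label{e:koebe}
K^{-1}\|\psi\|\,|z-w|\le|\psi(z)-\psi(w)|\le K\|\psi\|\,|z-w|
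\end{equation}
for $z,w\in\overline{D(x,r)}$. By expansion there are $C_0\ge1$ and $\vartheta<1$, independent of $x$ and $r$, such that
\begin{equation}\label{e:exp}
\|\psi\|\le C_0\vartheta^{n(\psi)}.
\end{equation}
We decrease $r$ so that $X_i$ contains the closed $KC_0r$-neighborhood of $J_i$ for each $i$, and so that $T|_J$ has two periodic orbits at distance larger than $2r$ from each other.

If $\psi$ is a branch for a word $\om$ of length $n\ge1$, then $\psi(\overline{D(x,r)})\subset X_{\om_1}$. So on this disc $T\circ\psi$ is a branch of order $n-1$, and $T^n\circ\psi=\mathrm{id}$. It follows that distinct branches at $x$ of the same order map $\overline{D(x,r)}$ to disjoint sets. It also follows that, for $z$ in this disc, $\psi(z)\in J$ if and only if $z\in J$.

\begin{lem}\label{l:orbit}
Let $J^r=\{z:\dist(z,J)<r\}$, and let $E\subset F(H)$ be compact. Then $g_\om(E)$ meets $J^r$ for only finitely many words $\om$. In particular, $\overline{H^*(E)}$ is a compact subset of $F(H)$, and it has the same intersection with $J^r$ as $H^*(E)$.
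\end{lem}

\begin{proof}
If $z\in E$ and $g_\om(z)\in D(x,r)$ with $x\in J$, then $z$ lies in the image of $D(x,r)$ under a branch of order $|\om|$. By \eqref{e:koebe} and \eqref{e:exp}, $\dist(z,J)\le KC_0r\vartheta^{|\om|}$. This bounds $|\om|$. The other statements follow, since each $g_\om(E)$ is a compact subset of $F(H)$.
\end{proof}

Choose a component $V$ of $F(H)$ with Euclidean diameter less than $r$, and a point $x\in\partial V$. Put $D=\overline{D(x,r)}$. Then $\overline V\subset\operatorname{int}D$, and some periodic orbit $O$ of $T|_J$ is disjoint from $D$. From now on all branches are at this point $x$.

For each branch $\psi$, the set $\psi(V)$ is connected, lies in $F(H)$, and has its boundary in $J$. So it is a component of $F(H)$. If $\chi(D)\subset D$, then $\psi\chi:=\psi\circ\chi$ extends to a branch, and by \eqref{e:koebe}
\begin{equation}\label{e:comp}
\|\psi\chi\|\ge K^{-1}\|\psi\|\,\|\chi\|.
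\end{equation}

\begin{lem}\label{l:families}
There are finite families of branches as follows. All their members have positive order, map $D$ into $D$, and have norm at most $1$.
\begin{itemize}
\item[(1)] A family $\cA$ of branches of one order with $S:=\sum_{\alpha\in\cA}\|\alpha\|^t\ge2K^t$.
\item[(2)] For any given $\eps>0$, a family $\cB$ such that for each $b\in\partial V$ some $\chi\in\cB$ satisfies $\chi(D)\subset D(b,\eps)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Fix $m$ with $T^m(J\cap D(x,r/2))=J$. For each branch $\psi$ of order $n$, choose a branch $\alpha_\psi$ of order $n+m$ with $\alpha_\psi(x)\in D(x,r/2)$ and $T^m(\alpha_\psi(x))=\psi(x)$. These branches are distinct, and $\|\alpha_\psi\|\ge\|\psi\|/\max_J|(T^m)'|$. Since $t<\delta(g)$, Remark~\ref{r:known}(3) gives $\sum_\psi\|\alpha_\psi\|^t\to\infty$ as $n\to\infty$. By \eqref{e:koebe} and \eqref{e:exp}, for large $n$ we have $\alpha_\psi(D)\subset D$ and $\|\alpha_\psi\|\le1$.

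(2) Let $b\in\partial V\subset J\cap\operatorname{int}D$. By exactness, \eqref{e:koebe} and \eqref{e:exp}, there are branches $\chi$ of arbitrarily large order with $\chi(D)\subset D\cap D(b,\eps/2)$. Such a branch also serves for all points within $\eps/2$ of $b$. Now use the compactness of $\partial V$.
\end{proof}

The next lemma is the geometric core of the proof. It says that every short vector carries some boundary point of a bounded open set well inside the set. No regularity of the boundary is needed.

\begin{lem}\label{l:slide}
Let $E\subset\C$ be an open set with $D(p,r_1)\subset E$ and $\diam E\le r_2$. For every $c\in\C$ with $0<|c|\le r_1/2$ there is $b\in\partial E$ such that
$$
D\Big(b+c,\frac{r_1}{4r_2}|c|\Big)\subset E.
$$
\end{lem}

\begin{proof}
Put $\kappa_0=r_1/(4r_2)$. For $0\le\tau\le r_2$, let $B_\tau$ be the closed disc with center $p-\tau c/|c|$ and radius $r_1/2-\kappa_0\tau\ge r_1/4$. Then $B_\tau\subset E$ for $\tau<r_1/2$, while $B_{r_2}\not\subset E$. Let $\tau_0$ be the least $\tau$ with $B_\tau\not\subset E$. Then $\tau_0\ge r_1/2\ge|c|$.

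Take $b\in B_{\tau_0}\setminus E$. It is a limit of points of the discs $B_\tau$ with $\tau<\tau_0$, so $b\in\partial E$. The disc $B_{\tau_0-|c|}$ is obtained from $B_{\tau_0}$ by translating by $c$ and increasing the radius by $\kappa_0|c|$. Hence $D(b+c,\kappa_0|c|)\subset B_{\tau_0-|c|}\subset E$.
\end{proof}

We now fix our constants. Choose a disc $D(p,r_1)\subset V$ and a family $\cA$ as in Lemma~\ref{l:families}, and put
$$
\kappa=\frac{r_1}{12K^2r},\quad \theta=\frac{r_1}{2K},\quad
\lambda=\min_{\alpha\in\cA}\frac{\|\alpha\|}{K},\quad
\sigma=\lambda\theta,\quad \eps=\frac{\kappa\sigma}{K}.
$$
Then $\kappa<1$, $\lambda\le1/2$ and $\eps\le r_1/2$. Let $\cB$ be the family of Lemma~\ref{l:families} for this $\eps$, and put
$$
\lambda'=\min_{\chi\in\cB}\frac{\|\chi\|}{K},\qquad
V_0=\{z\in V:\dist(z,\partial V)\ge\eps\}.
$$
The set $V_0$ is compact and contains $D(p,r_1/2)$. By \eqref{e:koebe}, every branch $\Psi$ satisfies
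\begin{equation}\label{e:inner}
D(\Psi(p),\theta\|\Psi\|)\subset\Psi(V_0).
\end{equation}

\begin{lem}\label{l:steer}
Let $\Psi$ be a branch, and let $c\in\C$ satisfy $\sigma\|\Psi\|\le|c|\le\theta\|\Psi\|$. Then there is $\chi\in\cB$ such that
$$
D(a+c,\kappa|c|)\subset\Psi(V_0)\quad\text{for all }a\in\Psi\chi(D).
$$
\end{lem}

\begin{proof}
The set $\Psi(V)$ contains a disc of radius $r_1\|\Psi\|/K$ and has diameter at most $Kr\|\Psi\|$. By Lemma~\ref{l:slide} there is $b\in\partial V$ with $D(\Psi(b)+c,3\kappa|c|)\subset\Psi(V)$. Choose $\chi\in\cB$ with $\chi(D)\subset D(b,\eps)$. If $a\in\Psi\chi(D)$, then $|a-\Psi(b)|\le K\eps\|\Psi\|\le\kappa|c|$. Hence $D(a+c,2\kappa|c|)\subset\Psi(V)$.

So each point of $D(a+c,\kappa|c|)$ has the form $\Psi(z)$ with $z\in V$, and its distance from $\Psi(\partial V)$ is at least $\kappa|c|\ge K\eps\|\Psi\|$. By \eqref{e:koebe}, $z\in V_0$.
\end{proof}

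Next we find two discs centered on $J$ which the relevant orbits of $H$ avoid. The interesting dynamics of the new generators will be confined to them.

\begin{lem}\label{l:discs}
There are discs $B=D(y,2\eta)$ and $B'=D(y',2\eta)$ with disjoint closures, and a branch $\gamma$ with $\gamma(D)\subset D(y,\eta)$, such that $g_1(B)\cap B=\emptyset$ and the sets
\begin{align*}
\Omega&=\{z\in F(H):H^*(z)\cap(\overline B\cup\overline{B'})=\emptyset\},\\
Y&=\{z\in B:g_i(z)\in\Omega\text{ for }i=1,\ldots,k\}
\end{align*}
have the following properties.
\begin{itemize}
\item[(1)] $\Omega$ and $Y$ are open subsets of $F(H)$, and $P(H)\subset\Omega$. If $E\subset\Omega$ is compact, then $\overline{H^*(E)}\subset\Omega$.
\item[(2)] If $\Psi=\gamma\chi_1\cdots\chi_n$ with $n\ge0$ and $\chi_i\in\cA\cup\cB$, then $\Psi(V_0)\subset Y$.
\end{itemize}
\end{lem}

\begin{proof}
Put
$$
Q=\bigcup_{\chi\in\cA\cup\cB}\ \bigcup_{j=0}^{n(\chi)}T^j(\chi(D)),\qquad
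C=\overline{H^*\Big(V_0\cup P(H)\cup\bigcup_{i\ne j}g_j(X_i)\Big)}.
$$
Both sets are compact, $D\subset Q$, and $C$ is a forward invariant subset of $F(H)$ by Lemma~\ref{l:orbit}. Every point of $Q$ has a $T$-iterate in $D$. Hence $Q\cap O=\emptyset$. Fix $y'\in O$.

Take $\alpha\in\cA$, and let $x_*\in J\cap D$ be the point to which the sets $\alpha^m(D)$ shrink. Its iterated $T$-preimages are dense in $J$, so some of them lie outside $Q$. Choose one, $y$, for which the integer $l\ge1$ with $T^l(y)=x_*$ is as small as possible. Then $y\notin Q$ and $T(y),\ldots,T^l(y)\in Q$. We have $y\ne y'$, because the orbit of $y$ meets $D$. Also $g_1(y)\in Q\cup C$, so $g_1(y)\ne y$.

Choose $\eta<r/2$ so small that $g_1(B)\cap B=\emptyset$ and that $\overline B$, $\overline{B'}$ and $Q\cup C$ are pairwise disjoint. Let $\gamma_0$ be the branch of order $l$ with $\gamma_0(x_*)=y$, and put $\gamma=\gamma_0\alpha^m$. For large $m$ we have $\gamma(D)\subset D(y,\eta)$, and $T^j(\gamma(D))$ misses $\overline B\cup\overline{B'}$ for $1\le j\le l$. For $l\le j\le n(\gamma)$ we have $T^j(\gamma(D))\subset Q$.

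Since $\overline B\cup\overline{B'}\subset J^r$, Lemma~\ref{l:orbit} shows that $\Omega$ is open and gives the statement on compact sets. We have $P(H)\subset C\subset\Omega$. The set $Y$ is open, and it misses $J=\bigcup_ig_i^{-1}(J)$. This proves (1).

For (2), let $z\in\Psi(V_0)\subset B$, and let $\om$ be a non-empty word. If $\om$ is an initial part of the word of $\Psi$, then $g_\om(z)\in T^j(\Psi(D))$ with $1\le j\le n(\Psi)$. This set lies in $T^j(\gamma(D))$ if $j\le n(\gamma)$, and in $Q$ otherwise. If $\om$ extends the word of $\Psi$, then the orbit of $z$ passes through $V_0$. If $\om$ deviates from that word, then the orbit passes through some $g_j(X_i)$ with $i\ne j$. In the last two cases $g_\om(z)\in C$. So $g_\om(z)\notin\overline B\cup\overline{B'}$ in all cases. As $z\in F(H)$, we get $z\in Y$.
\end{proof}

We can now construct the set of admissible positions for the attracting fixed point.

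\begin{lem}\label{l:cantor}
There are $\mu_0\in(0,1/4]$ and $v_0>0$ with the following property. Let $0<|\mu|<\mu_0$ and $0<|v|<v_0$, and put $c_n=v\mu^n$. Then there is a compact set $A(v,\mu)\subset J\cap D(y,\eta)$ with $\cH^t(A(v,\mu))>0$ such that each $a\in A(v,\mu)$ satisfies the following.
\begin{itemize}
\item[(1)] For every $n\ge0$, the disc $D(a+c_n,\kappa|c_n|)$ lies in $Y\cap V_n$, where the $V_n$ are components of $F(H)$ with $\diam V_n\to0$.
\item[(2)] The point $a$ is a limit of points $a'\in Y\cap D(y,\eta)$ such that $D(a'+c_n,\kappa|c_n|)\subset Y$ for every $n\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Choose an integer $L\ge1$ with $2^L\ge(\lambda')^{-t}$, and put
$$
\mu_0=\lambda^{L+1}\lambda',\qquad v_0=\lambda^L\sigma\|\gamma\|.
$$
We build a tree whose vertices are pairs $(\Psi,n)$, consisting of a branch and an index $n\ge0$. The root is $(\gamma,0)$. Every vertex will satisfy
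\begin{equation}\label{e:inv}
|c_n|\le\theta\|\Psi\|.
\end{equation}
Call $(\Psi,n)$ \emph{free} if $|c_n|<\sigma\|\Psi\|$. Its children are then the pairs $(\Psi\alpha,n)$ with $\alpha\in\cA$. They satisfy \eqref{e:inv}, because $\theta\|\Psi\alpha\|\ge\theta\lambda\|\Psi\|=\sigma\|\Psi\|$ by \eqref{e:comp}.

Otherwise call $(\Psi,n)$ \emph{forced}. Then Lemma~\ref{l:steer} applies with $c=c_n$ and gives some $\chi\in\cB$. We give the vertex the single child $(\Psi\chi,n+1)$. For this child,
\begin{equation}\label{e:room}
|c_{n+1}|<\mu_0\theta\|\Psi\|\le\lambda^L\sigma\|\Psi\chi\|.
\end{equation}
The root likewise satisfies $|c_0|<\lambda^L\sigma\|\gamma\|$. Hence \eqref{e:inv} holds at every vertex. Moreover, on any path the first $L$ vertices with a given index are free. Along an infinite path $\|\Psi\|\to0$ by \eqref{e:exp}. So the path contains exactly one forced vertex $(\Psi_n,n)$ for each $n\ge0$.

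The sets $\Psi(D)$ along an infinite path decrease to a point of $J\cap\gamma(D)$. Let $A=A(v,\mu)$ be the compact set of all these points. If $a$ corresponds to a given path, then Lemmas~\ref{l:steer} and~\ref{l:discs} give
$$
D(a+c_n,\kappa|c_n|)\subset\Psi_n(V_0)\subset Y.
$$
This proves (1), with $V_n=\Psi_n(V)$.

For (2), let $(\Psi,m+1)$ be the child of $(\Psi_m,m)$, and put $a'=\Psi(p)$. Then $a'\in Y\cap D(y,\eta)$, and $a'\to a$ as $m\to\infty$. For $n\le m$, the point $a'$ belongs to the image of $D$ under the child of $(\Psi_n,n)$. So Lemma~\ref{l:steer} gives $D(a'+c_n,\kappa|c_n|)\subset Y$. For $n>m$ we use \eqref{e:room}, the inequality $2\sigma\le\theta$, and \eqref{e:inner}:
$$
D(a'+c_n,\kappa|c_n|)\subset D(a',2|c_{m+1}|)\subset D(a',\theta\|\Psi\|)\subset\Psi(V_0)\subset Y.
$$

It remains to estimate $\cH^t(A)$. The children of a free vertex $(\Psi,n)$ have images at mutual distance at least $\rho\|\Psi\|/K$, where $\rho>0$ is the least distance between the sets $\alpha(D)$, $\alpha\in\cA$. Define a probability measure $\nu$ on $A$ as follows. A forced vertex passes all its mass to its child. A free vertex passes the fraction $\|\alpha\|^t/S$ to the child given by $\alpha$.

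Consider the ratio $\nu(\Psi(D))/\|\Psi\|^t$. By \eqref{e:comp}, it is multiplied by at most $K^t/S\le1/2$ at a free vertex, and by at most $(\lambda')^{-t}\le2^L$ at a forced vertex. Each forced vertex is preceded by at least $L$ free vertices with the same index. Therefore
$$
\nu(\Psi(D))\le\|\gamma\|^{-t}\|\Psi\|^t
$$
at every vertex. In particular $\nu$ has no atoms.

Let $E\subset A$ be a closed set with at least two points, and let $(\Psi,n)$ be the deepest vertex with $E\subset\Psi(D)$. This vertex is free, and $E$ meets the images of two of its children. So $\diam E\ge\rho\|\Psi\|/K$, and
$$
\nu(E)\le\big(K/(\rho\|\gamma\|)\big)^t(\diam E)^t.
$$
The mass distribution principle gives $\cH^t(A)>0$.
\end{proof}

We turn to the new generators. Put $\cM_d^0=\{\varphi\in\cM_d:\varphi(0)=0\}$. This is a submanifold of real codimension $2$.

\begin{lem}\label{l:phi}
Let $d\ge2$ and $R>0$. There are a number $v$ with $0<|v|<v_0$ and a non-empty open set $\Phi\subset\cM_d^0$ such that each $\varphi\in\Phi$ has the following properties, where $\mu=\varphi'(0)$ and $\Delta=D(v,\kappa|v|/2)$.
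\begin{itemize}
\item[(1)] $0<|\mu|<\mu_0$, and $\varphi^n(\Delta)\subset D(v\mu^n,\kappa|v\mu^n|)$ for all $n\ge0$.
\item[(2)] In the rational case, $\CV(\varphi)\subset\Delta$ and $\varphi(\oc\setminus D(0,\eta))\subset\Delta$.
\item[(3)] In the polynomial case, $\CV(\varphi)\setminus\{\infty\}\subset\Delta$, and $|\varphi(z)|>R$ for $|z|\ge\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $0<|\mu|\le1/4$ and that
\begin{equation}\label{e:lin}
\sup_{0<|z|\le2|v|}\frac{|\varphi(z)-\mu z|}{|z|^2}<\frac{\kappa|\mu|}{32|v|}.
\end{equation}
Then $|\varphi(z)|\le|z|/2$ for $|z|\le2|v|$. For $z\in\Delta$ we can therefore write $\varphi^n(z)=\mu^nz\prod_{j<n}(1+e_j)$ with $|e_j|\le2^{1-j}\kappa/32$. The product differs from $1$ by at most $e^{\kappa/8}-1\le\kappa/4$. Hence
$$
|\mu^{-n}\varphi^n(z)-v|\le|z-v|+\kappa|z|/4<\kappa|v|.
$$
So \eqref{e:lin} implies the inclusions in (1). For fixed $v$, the conditions $0<|\mu|<\mu_0$, \eqref{e:lin}, (2) and (3) are open. It suffices to find one pair $(v,\varphi)$ satisfying them.

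We first choose a model $u\in\cM_d$ with $u(0)=0$ and $u'(0)=1$. In the polynomial case take
\begin{equation}\label{e:model}
u(\zeta)=1-(1-\zeta/d)^d,
\end{equation}
whose only finite critical value is $1$. In the rational case take any map of degree $d$, and postcompose it with a M\"obius map so that its critical values and its value at $\infty$ lie in $D(1,\kappa/2)$. Then $0$ has a finite non-critical preimage. Precomposing with an affine map, we obtain $u(0)=0$ and $u'(0)=1$.

Put $\varphi(z)=v\,u(\mu z/v)$. Since $u(\zeta)=\zeta+O(\zeta^2)$, condition \eqref{e:lin} holds for all $v\ne0$ once $\mu\ne0$ is small enough. Fix such a $\mu$ with $|\mu|<\mu_0$. We have $\CV(\varphi)=v\cdot\CV(u)$, as required. Now let $v\to0$. Uniformly for $|z|\ge\eta$, we have $\varphi(z)/v\to u(\infty)\in D(1,\kappa/2)$ in the rational case, and $|\varphi(z)|\ge\mathrm{const}\cdot|v|^{1-d}\to\infty$ in the polynomial case. So (2) or (3) holds for small $v$.
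\end{proof}

Since $\infty\in\Omega$, we can fix $R$ such that $a+z\in\Omega$ whenever $a\in D(y,\eta)$ and $|z|>R$. Let $v$, $\Delta$ and $\Phi$ be given by Lemma~\ref{l:phi} for this $R$ and $d=d_{k+1}$. For $j\ge k+2$ put
$$
\mathcal U_j=\{h\in\cM_{d_j}:\CV(h)\cup h(\oc\setminus B')\subset\Omega\}.
$$
This set is open, and it is not empty. Indeed, fix $z_0\in\Omega\cap\C$. In the rational case $\mathcal U_j$ contains $z_0+\tau\sum_{i=1}^{d_j}(z-b_i)^{-1}$ for distinct $b_i\in B'$ and small $\tau\ne0$. In the polynomial case it contains $z_0+\tau(z-y')^{d_j}$ for large $\tau$.

\begin{lem}\label{l:dyn}
Let $\varphi\in\Phi$, $a\in D(y,\eta)$, and $f_j\in\mathcal U_j$ for $j\ge k+2$. Put
$$
f_{k+1}(z)=a+\varphi(z-a),\qquad U_n=a+\varphi^n(\Delta),
$$
and $G=\langle g_1,\ldots,g_k,f_{k+1},\ldots,f_s\rangle$. Suppose that $U_n\subset Y$ for all $n\ge0$.
\begin{itemize}
\item[(1)] The set $W=\Omega\cup\bigcup_{n\ge0}U_n$ lies in $F(G)$ and contains the critical values of all the generators.
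\item[(2)] If also $a\in Y$, then $G$ is expanding.
\end{itemize}
\end{lem}

\begin{proof}
(1) Every point outside $B$ has distance at least $\eta$ from $a$. So Lemma~\ref{l:phi} gives
\begin{equation}\label{e:collapse}
f_{k+1}(\oc\setminus B)\subset
\begin{cases}
U_0&\text{in the rational case,}\\
\Omega&\text{in the polynomial case.}
\end{cases}
\end{equation}
Since $\Omega\cap B=\emptyset$ and $f_{k+1}(U_n)=U_{n+1}$, we get $f_{k+1}(W)\subset W$. The maps $g_i$ send both $\Omega$ and $Y$ into $\Omega$. The maps $f_j$ with $j\ge k+2$ send $W$ into $\Omega$, because $W\cap B'=\emptyset$. So $W$ is open, forward invariant, and omits $B'$. Hence $W\subset F(G)$. It contains the critical values by Lemmas~\ref{l:discs} and~\ref{l:phi} and by the definition of $\mathcal U_j$.

(2) Choose a disc $\Delta'\subset Y$ centered at $a$ with $f_{k+1}(\Delta')\subset\Delta'$. The argument above applies to $W\cup\Delta'$, so $a\in F(G)$. Put
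$$
E=\CV(f_{k+1})\cup f_{k+1}(\oc\setminus B).
$$
This compact set lies in the union of the disjoint open sets $U_0$ and $\Omega$. So $E\cap U_0$ and $E\cap\Omega$ are compact. The set
$$
Z_0=\{a\}\cup\bigcup_{n\ge0}f_{k+1}^n(E\cap U_0)
$$
is a compact subset of $Y\cap F(G)$. Let $E'$ be the union of $E\cap\Omega$, $P(H)$, the sets $g_i(Z_0)$, and the sets $\CV(f_j)\cup f_j(\oc\setminus B')$ for $j\ge k+2$. It is a compact subset of $\Omega$. By Lemma~\ref{l:discs}(1), so is $Z_1=\overline{H^*(E')}$.

The compact set $Z_0\cup Z_1\subset F(G)$ contains all critical values of the generators. Each generator other than $f_{k+1}$ maps it into $Z_1$. Also $f_{k+1}(Z_0)\subset Z_0$ and $f_{k+1}(Z_1)\subset E\subset Z_0\cup Z_1$. Hence $P(G)\subset Z_0\cup Z_1\subset F(G)$, and $G$ is expanding by Remark~\ref{r:known}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bowen}]
Let $\varphi\in\Phi$, $a\in A(v,\varphi'(0))$, and $f_j\in\mathcal U_j$ for $j\ge k+2$. We use the notation of Lemma~\ref{l:dyn}, and show that $(f_{k+1},\ldots,f_s)\in\cW_g$.

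By Lemmas~\ref{l:cantor}(1) and~\ref{l:phi}(1), $U_n\subset Y\cap V_n$ for all $n$. So Lemma~\ref{l:dyn}(1) applies and gives (W2). Let $U$ be the component of $F(G)$ containing $U_0$. Since $F(G)\subset F(H)$, the component of $F(G)$ containing $f_{k+1}^n(U)$ lies in $V_n$. As $\diam V_n\to0$, the component $U$ is wandering.

In the rational case, let $z$ be any point of $F(G)$. Either $z\notin B$ or $g_1(z)\notin B$. By \eqref{e:collapse}, either $f_{k+1}(z)$ or $f_{k+1}(g_1(z))$ lies in $U$. So the orbit of every component contains $U$, and every component is wandering. This proves (W1).

The set $U_0$ contains a critical value of $f_{k+1}$, whose $f_{k+1}$-orbit converges to $a\in J\subset J(G)$. Hence $G$ is not hyperbolic. If we replace $a$ by the points $a'$ of Lemma~\ref{l:cantor}(2), we obtain expanding semigroups by Lemma~\ref{l:dyn}(2). This proves (W3).

The parameters $(\varphi,f_{k+2},\ldots,f_s)$ range over a non-empty open subset of a manifold of real dimension $N-2$. For each of them the admissible points $a$ form a set of positive $\cH^t$-measure. By Lemma~\ref{l:eil}, the set of all admissible $(a,\varphi,f_{k+2},\ldots,f_s)$ has positive $\cH^{N-2+t}$-measure. Finally, the map $(a,\varphi)\mapsto a+\varphi(\,\cdot-a)$ from $\C\times\Phi$ to $\cM_{d_{k+1}}$ is locally biholomorphic, because a fixed point with multiplier different from $1$ depends holomorphically on the map. Therefore $\cH^{N-2+t}(\cW_g)>0$.
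\end{proof}

To reach full dimension we need open sets of maps to which Theorem~\ref{t:bowen} applies with $\delta$ close to $2$.

\begin{lem}\label{l:base}
For every $d\ge2$ and $t<2$ there is a non-empty open set $\mathcal G\subset\cM_d$ such that each $g\in\mathcal G$ is expanding, has small components, and satisfies $\delta(g)>t$.
\end{lem}

\begin{proof}
Centers of hyperbolic components accumulate at every boundary point of the Mandelbrot set. So by Theorem~\ref{t:sh} there is $q(z)=z^2+c$ with $\HD(J(q))>t$ for which $0$ is periodic of period at least two. The map $q$ is expanding and $J(q)$ is connected. Its Fatou set has at least three components, hence infinitely many. Only finitely many of them have diameter larger than a given positive number (\cite[\S19]{Mi}). Thus $q$ has small components.

We use the following stability property. Let $h_0$ be an expanding rational map with $\HD(J(h_0))>t$ and with small components. Let $h_\tau$ be rational maps, possibly of a different degree, which form a holomorphic perturbation of $h_0$ on a neighborhood of $J(h_0)$. For small $\tau$ the set $J(h_0)$ moves holomorphically to an expanding invariant set of $h_\tau$. The motion extends to quasiconformal homeomorphisms $\iota_\tau$ of $\oc$ whose dilatations tend to $1$ as $\tau\to0$. (See \cite[Property (1.2) and Lemma 3.1]{Sh}; the proofs use the maps only near the expanding set.) Since $\iota_\tau(J(h_0))\subset J(h_\tau)$, we get $\HD(J(h_\tau))>t$ for small $\tau$. Also, $\iota_\tau$ maps the small components of $F(h_0)$ to arbitrarily small open sets with boundary in $J(h_\tau)$. If $h_\tau$ is expanding, then $J(h_\tau)$ is nowhere dense, so each of these sets contains a component of $F(h_\tau)$. Thus $h_\tau$ has small components.

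If $d=2$, put $g_0=q$. If $d\ge3$, put $g_0(z)=q(z)+\tau z^d$ with $\tau\ne0$ small. We check that $g_0$ is then expanding. The critical point $0$ is attracted to the continuation of the attracting cycle of $q$. Put $\rho=|\tau|^{-1/(d-2)}$. The other finite critical points satisfy $\tau z^{d-2}=-2/d$, so they have modulus at least $2\rho/3$. Their images $(1-2/d)z^2+c$ have modulus larger than $2\rho$ when $\rho$ is large. For $|z|\ge2\rho$ we have $|g_0(z)|\ge|z|^2-|c|\ge2|z|$. So these critical points escape to $\infty$.

By the stability property, $g_0$ has small components and $\delta(g_0)=\HD(J(g_0))>t$. By the same property and the openness of $\Exp(1)$, a small neighborhood of $g_0$ in $\cM_d$ can be taken as $\mathcal G$.
\end{proof}

We are ready to prove the main theorem.

\begin{thm}\label{t:full}
Let $s\ge2$ and $d_1,\ldots,d_s\ge2$. In both the rational and the polynomial case,
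$$
\HD(\cW(d_1,\ldots,d_s))=\sum_{j=1}^s\dim_\R\cM_{d_j}.
$$
\end{thm}

\begin{proof}
Let $m$ denote the right-hand side. Fix $0<t<2$, and let $\mathcal G\subset\cM_{d_1}$ be given by Lemma~\ref{l:base}. Theorem~\ref{t:bowen} with $k=1$ shows that $\cH^{N-2+t}(\cW_g)>0$ for every $g\in\mathcal G$, where $N=m-\dim_\R\cM_{d_1}$. By Lemma~\ref{l:eil}, $\cH^{m-2+t}(\cW)>0$. Let $t\to2$.
\end{proof}

\section{Remarks and examples}\label{s:ex}

We first combine Theorem~\ref{t:bowen} with the known lower bounds for the Bowen parameter. We then give two examples which do not use the Cantor set construction.

\begin{ex}
Let $g=(g_1,\ldots,g_k)$ be an expanding, postcritically bounded polynomial multi-map, and put $d=d_1+\cdots+d_k$. By \cite{SU2}, $\delta(g)\ge\log d/\sum_j\frac{d_j}{d}\log d_j$. So if $g$ is separated and has small components, the codimension of $\cW_g$ is at most
$$
2-\frac{\log d}{\sum_{j=1}^k\frac{d_j}{d}\log d_j}.
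$$
For instance, let $g_1$ and $g_2$ be the second iterates of $z^2-1$ and $z^2/4$. By \cite[Section 4]{SU2}, this pair is expanding and satisfies the separating open set condition, and $3/2<\delta(g)=\HD(J(H))<2$. It has small components, because $J(H)$ is nowhere dense and contains the Julia set of $z^2-1$. Hence, in every degree at least two, the maps $f_3$ for which $\langle g_1,g_2,f_3\rangle$ has a wandering domain form a set of real codimension less than $1/2$.
\end{ex}

\begin{ex}\label{ex:quad}
Let $\beta=(1+\sqrt5)/2$, $\mu=1/(2\beta)$ and $|M|\ge30$. Then the two quadratic polynomials
$$
g(z)=z^2-1,\qquad f(z)=-\beta+\mu(z+\beta)+M(z+\beta)^2
$$
generate a semigroup with a wandering domain.

To see this, let $\psi(z)=\sqrt{z+1}$ on $\{\operatorname{Re}z>-1\}$, and put $D_0=D(0,1/4)$. Since $g(D_0)=D(-1,1/16)$ and $g^2(D_0)\subset D_0$, the bounded open set
$$
Y_0=D(-1,1/16)\cup\bigcup_{n\ge0}\psi^n(D_0)
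$$
is forward invariant under $g$. It satisfies $\operatorname{Re}(z+\beta)>1/2$ on $Y_0$. For $n\ge1$ put $E_n=-\psi^n(D_0)$, so that $g(E_n)\subset Y_0$.

The sets $E_n$ lie in distinct components of $F(g)$. Otherwise, applying an iterate of $g$, we would find $0$ and some $\psi^j(0)\ge1$ in the same component. That component is simply connected and symmetric about $\R$, so it would contain $1$. Applying $g$, we would find the two points $-1$ and $0$ of an attracting cycle in the same component, which is impossible.

The map $\psi$ has the attracting fixed point $\beta$, with multiplier $\mu$. By Koenigs' theorem, $\mu^{-n}(\beta-\psi^n)$ converges locally uniformly to a univalent function vanishing at $\beta$. Its value $w$ at $0$ is positive. So there are $\kappa\in(0,1)$ and $n_0\ge1$ such that
\begin{equation}\label{e:window}
D(-\beta+\mu^nw,\kappa\mu^nw)\subset E_n\qquad(n\ge n_0).
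\end{equation}
Similarly, $\mu^{-n}(f^n+\beta)$ converges near $-\beta$ to a univalent function vanishing at $-\beta$. This function takes the value $\mu^mw$ for some $m\ge n_0$. Hence there are a disc $U$ and an integer $n_1$ such that $f^n(U)\subset E_{n+m}$ for $n\ge n_1$. Put
$$
W=Y_0\cup\{z\in\oc:|z|>2\}\cup\bigcup_{n\ge n_1}f^n(U).
$$
Then $g(W)\subset W\subset F(g)$. On the first two sets we have $|z+\beta|\ge3/8$, and so $|f(z)|\ge\frac38(\frac{45}4-\frac13)-\beta>2$. Thus $f(W)\subset W$, and $W\subset F(\langle f,g\rangle)$. The component containing $f^{n_1}(U)$ is wandering.
\end{ex}

\begin{ex}
There is a postcritically bounded polynomial semigroup with two generators which has a wandering domain. We keep $g$, $\beta$, $\mu$, $w$, $\kappa$ and $Y_0$ from Example~\ref{ex:quad}, and change $f$.

Choose $\ell_0\ge1$ such that $Y_0+\beta\subset D(\ell,\ell-1/4)$ for all $\ell\ge\ell_0$. The polynomials $u$ in \eqref{e:model} converge locally uniformly as $d\to\infty$. So we can fix $j$ with $\mu^j\le1/4$ such that $\varphi(z)=v\,u(\mu^jz/v)$ satisfies \eqref{e:lin}, with multiplier $\mu^j$, for all $d\ge2$ and all $v\ne0$. Take $v=\mu^iw$ with $i$ large, and choose the integer $d$ so that $\ell:=dv\mu^{-j}\in[\ell_0,\ell_0+1]$. Then $d\to\infty$ as $i\to\infty$, and
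$$
\varphi(z)=v\big(1-(1-z/\ell)^d\big).
$$
Hence for large $i$ the map $\varphi$ sends $Y_0+\beta$ into $\Delta=D(v,\kappa v/2)$.

Put $f(z)=-\beta+\varphi(z+\beta)$ and $U_n=-\beta+\varphi^n(\Delta)$. By the first part of the proof of Lemma~\ref{l:phi} and by \eqref{e:window}, we have $U_n\subset E_{i+jn}$. The bounded open set $Y_0\cup\bigcup_{n\ge0}U_n$ is forward invariant under $f$ and $g$. It contains their finite critical values $-\beta+v$ and $-1$. So $\langle f,g\rangle$ is postcritically bounded, and the component of its Fatou set containing $U_0$ is wandering.
\end{ex}

\begin{rem}
Two questions are not answered here. First, we do not know whether the multi-maps with a wandering domain form a set of Lebesgue measure zero. Theorem~\ref{t:full} shows that such a statement could not be proved by a dimension estimate. Second, in all our examples the orbit of the wandering domain contains a component which some element of $G$ maps into itself. We do not know whether this holds for every Fatou component of every finitely generated semigroup with generators of degree at least two.
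\end{rem}

\begin{thebibliography}{99}

\bibitem{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016), 263--313.

\bibitem{Co} M. Comerford, \emph{Conjugacy and counterexample in random iteration}, Pacific J. Math. 211 (2003), 69--80.

\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{HM} A. Hinkkanen and G. J. Martin, \emph{The dynamics of semigroups of rational functions I}, Proc. London Math. Soc. (3) 73 (1996), 358--384.

\bibitem{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, third edition, Princeton University Press, 2006.

\bibitem{PV} H. Peters and L. R. Vivas, \emph{Polynomial skew-products with wandering Fatou-disks}, Math. Z. 283 (2016), 349--366.

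\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal Fractals: Ergodic Theory Methods}, Cambridge University Press, 2010.

\bibitem{Sh} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998), 225--267. Statements are numbered as in arXiv:math/9201282.

\bibitem{Sul} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. 122 (1985), 401--418.

\bibitem{S1} H. Sumi, \emph{On dynamics of hyperbolic rational semigroups}, J. Math. Kyoto Univ. 37 (1997), 717--733.

\bibitem{S2} H. Sumi, \emph{On Hausdorff dimension of Julia sets of hyperbolic rational semigroups}, Kodai Math. J. 21 (1998), 10--28.

\bibitem{S3} H. Sumi, \emph{Skew product maps related to finitely generated rational semigroups}, Nonlinearity 13 (2000), 995--1019.

\bibitem{S4} H. Sumi, \emph{Dynamics of sub-hyperbolic and semi-hyperbolic rational semigroups and skew products}, Ergodic Theory Dynam. Systems 21 (2001), 563--603.

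\bibitem{S5} H. Sumi, \emph{Dimensions of Julia sets of expanding rational semigroups}, Kodai Math. J. 28 (2005), 390--422.

\bibitem{SU1} H. Sumi and M. Urba\'nski, \emph{Real analyticity of Hausdorff dimension for expanding rational semigroups}, Ergodic Theory Dynam. Systems 30 (2010), 601--633.

\bibitem{SU2} H. Sumi and M. Urba\'nski, \emph{Bowen parameter and Hausdorff dimension for expanding rational semigroups}, Discrete Contin. Dyn. Syst. 32 (2012), 2591--2606.

\bibitem{SU3} H. Sumi and M. Urba\'nski, \emph{Transversality family of expanding rational semigroups}, Adv. Math. 234 (2013), 697--734.

\bibitem{U} M. Urba\'nski, \emph{The Hausdorff dimension of the set of points with nondense orbit under a hyperbolic dynamical system}, Nonlinearity 4 (1991), 385--397.

\bibitem{Ye} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

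\bibitem{ZR} W. Zhou and F. Ren, \emph{The Julia sets of the random iteration of rational functions}, Chinese Sci. Bull. 37 (1992), 969--971.

\end{thebibliography}

\end{document}
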